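# Integrable deformations of the Riemann hierarchy: classification, and a counterexample to Hodge universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, to all orders, the integrable deformations of $u_t=uu_x$ with nonzero dispersion or viscosity. Each is the KdV or Burgers hierarchy written in field-dependent times. This proves the Arsie–Lorenzoni–Moro conjecture and its viscous counterpart. We also solve Dubrovin's classification problem for Hamiltonian deformations with nonzero dispersion and arbitrary functional parameters. Finally, we disprove the Hodge universality conjecture of Dubrovin–Liu–Yang–Zhang in its remaining case: there is a nontrivial tau-symmetric deformation with zero dispersion, whose Hamiltonian begins $\int(u^3/6+\varepsilon^{18}u_{xx}^9+\cdots)\,dx$.

## 1. Introduction

### Setting

Let $\mathcal A$ be the algebra of formal sums of monomials in $u=u_0,u_1,u_2,\dots$, with $\partial u_j=u_{j+1}$ and $\deg u_j=j$. The degree records the power of the small parameter $\varepsilon$, which we suppress. Let $I$ be the ideal of elements with no part of degree zero. Write
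$$D_P=\sum_j(\partial^jP)\frac{\partial}{\partial u_j},\qquad [P,Q]=D_PQ-D_QP,\qquad u^{[n]}=\frac{u^n}{n!},$$
with $u^{[n]}=0$ for $n<0$.

A *deformation* is an equation $u_t=X$ with $X=uu_1+(\text{degree}\ge2)$. It is *integrable* if for every $i$ it commutes with some $X_i=u^{[i]}u_1+(\text{degree}\ge 2)$. It is *even* (in $\varepsilon$) if $X$ has only odd degrees. A *Miura transformation* is a substitution $u\mapsto u+Z$ with $Z\in I$.

For $P\in I$ put $\omega_P(u,k)=\sum_j k^j\,(\partial P/\partial u_j\bmod I)$. For a deformation,
$$\omega_X=uk+\sum_{j\ge1}c_j(u)k^{j+1}$$
is the dispersion relation at a constant solution, and it is Miura invariant [ALM2].

Local functionals form the space $\mathcal F=\mathcal A/(\mathbb C+\partial\mathcal A)$, with bracket $\{F,G\}=\int\frac{\delta F}{\delta u}\partial\frac{\delta G}{\delta u}$. A Hamiltonian $H=\int u^3/6+(\text{degree}\geq 2)$ is *integrable* if for every $i$ it commutes with some $H_i=\int u^{[i+2]}+(\text{degree}\geq 2)$. *Canonical transformations* are products of the maps $\exp\{F,\cdot\}$. A functional is in *standard form* if it equals
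$$\int\Big(A_0(u)+A_1(u)u_1^2+\sum_\lambda a_\lambda(u)\,u_{\lambda_1}u_{\lambda_2}\cdots\Big),\tag{1}$$
where $\lambda$ runs over partitions with $\lambda_1=\lambda_2$ and all parts at least 2. For $g\ge2$, let $A_g(u)$ be the coefficient of $u_2^g$.

### Previous results

Xu and Yang [XY] describe the Galilean symmetry of the KdV and Hodge hierarchies. For the bracket above, Galilean symmetry reads $\partial_uH_i=H_{i-1}$, and it is equivalent to tau-symmetry [BR, Remark 3.3]. The *Hodge universality conjecture* [DLYZ] asserts a converse: every nontrivial tau-symmetric deformation is equivalent to a Hodge hierarchy. It is one of four classification conjectures.

1. **Dispersive equations.** Arsie, Lorenzoni and Moro [ALM2] conjectured that integrable conservation laws with $c_1=0$, $c_2\neq0$ are even and are classified by arbitrary functions $c_2,c_4,\dots$. This was checked to finite order. Buryak and Rossi [BR] proved existence for *constant* $c_{2g}$. See [BXY] for the status in 2026.
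2. **Viscous equations.** For $c_1\ne0$, the conjectured parameters are two functions in general [LZ] and one function for conservation laws [ALM1]; see the table in [ALM2].
3. **Hamiltonian equations.** Dubrovin [D] treated order $\varepsilon^4$, and [DGK] went to order $\varepsilon^8$. The conjecture, recorded in [YZ], is that the functions $A_g(u)$ are free and determine all other coefficients.
4. **Tau-symmetric equations.** Here the coefficients $A_1$ and $a_\lambda$ are constants. For $A_1\ne0$, Buryak and Rossi [BR] proved existence, and Hernández Iglesias [HI] proved uniqueness. The remaining assertion of [DLYZ, Conjecture 6.1] is that $A_1=0$ forces $H=\int u^3/6$. In [HI] this case is deferred to a separate paper, which I have not seen.

### New results

**Theorem A.** Consider integrable deformations with $c_1(0)=0$ and $c_2(0)\ne0$.

1. Each is Miura equivalent to an even conservation law. In particular $c_j=0$ for odd $j$.
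2. Two of them are Miura equivalent if and only if they have the same $c_2,c_4,\dots$.
3. Every sequence $c_2,c_4,\ldots\in\mathbb C[[u]]$ with $c_2(0)\ne0$ occurs.
4. Up to scaling, a change of variable $u\mapsto\phi(u)$ and a Miura transformation, each is a linear combination of the flows of the KdV hierarchy written in the times
$$\tilde t_a=t_a+\sum_{b\ge0}V_{ab}\,\frac{\partial\log\tau}{\partial t_b},\qquad V_{ab}\in\mathbb C .$$

**Theorem B.** For any $\alpha,\beta\in\mathbb C[[u]]$ with $\alpha(0)\ne0$, there is exactly one Miura class of integrable deformations $X=uu_1+\alpha u_2+\beta u_1^2+(\text{degree}\ge3)$. It contains a conservation law if and only if $\beta=\alpha'$.

**Theorem C.** For any $A_1,A_2,\ldots\in\mathbb C[[u]]$ with $A_1(0)\neq0$, exactly one integrable Hamiltonian in standard form has these coefficients. It has only even degrees. Every canonical equivalence class of integrable Hamiltonians with $A_1(0)\neq0$ contains exactly one of these.

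**Theorem D.** The Hodge universality conjecture is false. For every $g\ge9$ there is a tau-symmetric integrable Hamiltonian
$$H=\int\Big(\frac{u^3}{6}+u_2^{\,g}+(\text{degree}>2g)\Big).$$
Its flow has $\omega_X=uk$, and it is Miura equivalent neither to $uu_1$ nor to a Hodge flow.

More generally, there is a family of pairwise Miura inequivalent tau-symmetric deformations with $\omega_X=uk$ that has $\sum_{0\le j\le(g-9)/3}p(j)$ free parameters at each order $\varepsilon^{2g}$. Here $p$ is the partition function.

Section 7 extends Theorems A–C to smooth and analytic coefficients. Theorem A also makes unconditional the consequences of the Arsie–Lorenzoni–Moro conjecture drawn in [BR]: the double ramification hierarchies of rank-one F-CohFTs give all its normal forms with constant parameters. I do not classify all deformations with $\omega_X=uk$, nor claim that order 18 is minimal in Theorem D.

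**Methods.** Divisibility arguments for symbols go back to Sanders and Wang [SW], and formal symmetries to Shabat and his school [MSS]. Expansion around KdV by weight appears in [K] and [HI], and the first-order terms of our change of times are the nonlocal terms in Kodama's normal form [K]. Bilinear deformations and field-dependent coordinates come from work on generalized $T\bar T$ deformations [BBL, SZ, CNT]. Transformations with poles in $u_1$ are familiar from quasi-triviality [LZ].

The proof of Theorem D, in Section 8, uses only Lemma 1 from the earlier sections.

## 2. Preliminaries

**Lemma 1.**

(a) The map $[uu_1,\cdot\,]$ is injective on elements of $\mathbb C[[u]][u_1^{\pm1},u_2,\dots]$ of any degree $d\ge2$.

(b) The map $D_{uu_1}$ is injective on functionals of positive degree. Its image is a complement to the space $\mathcal N$ of standard forms.

*Proof.* (a) Put $\xi=D_{uu_1}-u\partial$. Then $[uu_1,u_1\zeta]=u_1\xi(\zeta)$, and $\xi$ commutes with $u_1^{-1}\partial$. The elements $x_j=(u_1^{-1}\partial)^{j-1}u_1^{-1}$ have degree $-1$, and the ring equals $\mathbb C[[u]][x_1^{\pm1},x_2,\dots]$. Since $\xi u=0$ and $\xi x_1=-1$, we have $\xi=-\partial/\partial x_1$. Its kernel has degree at most $0$, whereas $\deg\zeta\ge1$.

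(b) This is the computation of [BR, Lemmas 2.2–2.3]. Write $u_\lambda=\prod u_{\lambda_i}$. A functional of positive degree is uniquely a sum of terms $\int f(u)u_\lambda$ with $\lambda_1=\lambda_2$, and the integrations by parts that achieve this decrease partitions lexicographically. If $\lambda$ has $\ell$ parts, $m_1$ of them equal to 1, then
$$D_{uu_1}\int fu_\lambda=(|\lambda|+\ell-m_1-1)\int fu_\lambda u_1+\text{lexicographically smaller terms}.$$
The coefficient is positive. The partitions $(\lambda,1)$ are exactly those omitted from (1). ∎

Hence a symmetry of a deformation is determined by its part of degree one, and a conserved functional by its part of degree zero. In particular the $X_i$ are unique and commute pairwise, and so do the $H_i$. By induction on the degree, canonical transformations bring any Hamiltonian to standard form.

### The two models

*KdV.* Give $u_j$ the weight $j+2$. Define homogeneous polynomials $h_a$ of weight $2a+2$ by
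$$h_{-1}=1,\qquad (2a+3)\,\partial h_{a+1}=(\partial^3+2u\partial+u_1)h_a .$$
Put $K_a=\partial h_a$ and $D_a=D_{K_a}$, so that $K_1=uu_1+u_3/3$. We use the following classical facts. The $D_a$ commute, and
$$\frac{\delta}{\delta u}\int h_{a+1}=\partial_uh_{a+1}=h_a .$$
The second derivatives $\Omega_{ab}$ of $\log\tau$ are polynomials of weight $2(a+b+1)$ with
$$\Omega_{a0}=h_a,\qquad D_c\Omega_{ab}\text{ symmetric in }a,b,c,\qquad \Omega_{ab}\equiv\frac{u^{a+b+1}}{a!\,b!\,(a+b+1)}\bmod I.$$
The linear term of $h_a$ is $u_{2a}/(2a+1)!!$. Hence
$$\omega_a:=\omega_{K_a}=\sum_{j=0}^a u^{[a-j]}\frac{k^{2j+1}}{(2j+1)!!}.\tag{2}$$

*Burgers.* Give $u_j$ the weight $j+1$. Put $\Omega_{0i}=(\partial+u)^iu/(i+1)!$ and $K_i=\partial\Omega_{0i}$, so that $K_1=uu_1+u_2/2$. By the Cole–Hopf substitution, the flows $D_i$ commute and $D_j\Omega_{0i}=D_i\Omega_{0j}$.

The scalings $X(u)\mapsto s^{-2}X(su)$ and $H(u)\mapsto s^{-3}H(su)$ let us assume $c_2(0)=1/3$ in Theorem A, $\alpha(0)=1/2$ in Theorem B, and $A_1(0)=-1/6$ in Theorem C. The part of lowest weight of $X$ is then $K_1$, and that of $H$ is $\int h_2$. *Relative weight* means weight in excess of that of the corresponding model object.

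A *cocycle* of relative weight $w$ is a sequence $Y_i\in I$, $i\geq1$, of relative weight $w$ with $[K_i,Y_j]=[K_j,Y_i]$. Let $\mathcal Z_w$ be the space of first components $Y_1$ of such cocycles. Let $\mathcal B_w\subset \mathcal Z_w$ be the subspace of elements $[K_1,Z]$ with $Z\in\mathcal A$.

**Lemma 2.** Let $X,X'$ be integrable deformations with lowest part $K_1$ that agree in relative weights less than $w$, where $w\geq1$. Then the part of $X-X'$ of relative weight $w$ lies in $\mathcal Z_w$. For two integrable Hamiltonians, the corresponding part $Y$ of $H-H'$ satisfies $D_2Y\in D_1\mathcal F$.

*Proof.* Let $\Delta=X_i-X_i'$, which has no terms of degree one. Then $[X,\Delta]=-[X-X',X_i']$. By Lemma 1, the part of $\Delta$ of lowest weight does not commute with $K_1$. Taking $X'=K_1$ first shows that $X_i=K_i+(\text{higher weight})$. For general $X'$ it follows that $\Delta$ has relative weight at least $w$. Now compare $[X_i,X_j]=0$ with $[X_i',X_j']=0$ in relative weight $w$. The Hamiltonian case is identical. ∎

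In particular, infinite linear combinations of the $X_i$ converge. So there is a symmetry $X_f=f(u)u_1+\cdots$ for every $f\in\mathbb C[[u]]$, and likewise for Hamiltonians.

### Symbols

The *length* of a monomial is its number of factors. A polynomial $P$ of length $n$ corresponds to a symmetric polynomial $\hat P(k_1,\dots,k_n)$, obtained by sending $u_{j_1}\cdots u_{j_n}$ to the symmetrization of $k_1^{j_1}\cdots k_n^{j_n}$.

Let $p_j=\sum_i k_i^j$. The operators $\partial$, $D_{u_j}$ and $[u_j,\cdot\,]$ multiply symbols by $p_1$, $p_j$ and $G_j=p_j-p_1^j$. Functionals of length $n$ correspond to $\mathbb C[p_2,\dots,p_n]$.

For $n=1,2,3$, the polynomial $G_3$ is respectively
$$0,\qquad -3k_1k_2(k_1+k_2),\qquad -3(k_1+k_2)(k_1+k_3)(k_2+k_3).$$
For $n\ge4$ it is prime in $\mathbb C[p_1,\dots,p_n]$, and it does not divide $G_5$. To see the latter, evaluate at $(\zeta,\zeta^2,\zeta^3,\zeta^4,0,\dots,0)$ with $\zeta=e^{2\pi i/5}$.

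## 3. Changing the times

Take either model and constants $V_{ab}$, with $b=0$ only in the Burgers case. Put $M_{ia}=\delta_{ia}+\sum_bV_{ab}\Omega_{bi}$. Define derivations $\tilde D_a$ and elements $\tilde\Omega_{ca}$ by
$$D_i=\sum_aM_{ia}\tilde D_a,\qquad \Omega_{ci}=\sum_aM_{ia}\tilde\Omega_{ca}.$$
Iteration solves these equations:
$$\tilde D_i=D_i-\sum_{a,b}V_{ab}\Omega_{bi}D_a+\cdots .$$
The series converge, because each factor $V_{ab}$ raises the relative weight by $2(a+b+1)$ for KdV and by $a+1$ for Burgers. We call this number the weight of $V_{ab}$.

Since $D_jM_{ia}=D_iM_{ja}$, the identities $[D_i,D_j]=0$ and $D_i\Omega_{cj}=D_j\Omega_{ci}$ become
$$\sum_{a,b} M_{ia}M_{jb}[\tilde D_a,\tilde D_b]=0,\qquad \sum_{a,b} M_{ia}M_{jb}(\tilde D_a\tilde\Omega_{cb}-\tilde D_b\tilde\Omega_{ca})=0 .$$
By induction on relative weight, the $\tilde D_a$ commute and $\tilde D_a\tilde\Omega_{cb}=\tilde D_b\tilde\Omega_{ca}$.

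The elements $\tilde D_0^nu=u_n+(\text{higher weight})$ are new coordinates on $\mathcal A$, and they lie in $I$ for $n\geq1$. In these coordinates $\tilde D_0$ is the total derivative. So $\tilde X_i=\tilde D_iu$ are commuting flows of the form $K_i+(\text{higher weight})$, with conserved densities $\tilde\Omega_{c0}$.

For $P\in I$ we have $\omega_{D_iP}=\omega_i\omega_P$. Define $\tilde\omega_a$ by $\omega_i=\sum_a(M_{ia}\bmod I)\,\tilde\omega_a$. Then $\omega_{\tilde X_i}(u,\tilde\omega_0)=\tilde\omega_i$, and therefore
$$\frac{\partial\omega_{\tilde X_1}}{\partial V_{ab}}\Big|_{V=0}=\omega_a\,\big(\Omega_{b0}\,\partial_k\omega_1-\Omega_{b1}\big)\bmod I.\tag{3}$$

Let $X(V,s,\phi)$ be the flow $\tilde X_1+\sum_{i\ge2}s_i\tilde X_i$, rewritten in the variable $\phi(u)=u+\sum_{i\ge2}\phi_iu^i$. Linear combinations of the $\tilde X_i$ give it symmetries with any prescribed part of degree one. So it is an integrable deformation whenever its own part of degree one is $uu_1$.

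## 4. Proof of Theorem A

We use the KdV model.

### Existence

All relative weights in $X(V,s,\phi)$ are even, so this flow is even. The part of its dispersion relation of relative weight $2m$ lies in
$$S_m=\operatorname{span}\{u^{m+1-j}k^{2j+1}:0\le j\le m+1\}.$$
This part is a linear function of the parameters of weight $2m$, plus a polynomial in those of smaller weight. The parameters of weight $2m$ are $\phi_{m+1}$, the $V_{ab}$ with $a+b=m-1$, and $s_{m+1}$. By (3), their contributions are
$$-u^{m+1}k,\qquad \omega_a\,\big(u^{[b+2]}+k^2u^{[b+1]}\big),\qquad \omega_{m+1}.\tag{4}$$
These have degrees $1,3,\dots,2m+3$ in $k$, so they form a basis of $S_m$. We can thus choose the parameters inductively to obtain any prescribed $c_2,c_4,\dots$. This proves part 3.

The densities $\tilde\Omega_{c0}$ equal $h_c+(\text{higher even weight})$. A linear combination of them therefore has the form $u+Z$ with $Z\in I$. Taking it as the new variable gives an even conservation law.

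### Cocycles

**Lemma 3.** Let $(Y_i)$ be a cocycle in which $Y_2$ has no linear term. If the shortest terms of $Y_1$ have length $n\ge4$, their symbol is divisible by $G_3$.

*Proof.* We have $G_3\ne0$ in lengths at least 2. So $[K_1,Y_2]=[K_2,Y_1]$ shows that $Y_2$ has no terms of length less than $n$. In length $n$ it gives $G_3\hat Y_2/3=G_5\hat Y_1/15$. ∎

**Lemma 4.** For $m\geq1$, $\dim\mathcal Z_{2m}/\mathcal B_{2m}\le m+1$.

*Proof.* Let $d_n$ be the dimension of the space of polynomials of weight $2m+2$ and length $n$. Polynomials of this weight have only even degrees. By Lemma 1 and the identity $[uu_1,f(u)]=-fu_1$, the map $[K_1,\cdot\,]$ is injective on them. Hence $\dim\mathcal B_{2m}=\sum d_n$.

Filter $\mathcal Z_{2m}$ by length. The graded pieces have the following dimensions at most.

- Length 1: $1=d_1$.
- Length 2: $d_2+1$, since modulo $G_3$ the symmetric polynomials of degree $2m+1$ are spanned by $p_1^{2m+1}$.
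- Length 3: $d_3+m$, since the quotient by $G_3$ is $\mathbb C[p_1,p_2]$, which has dimension $m$ in degree $2m-1$.
- Length $n\ge4$: $d_n$, by Lemma 3, after subtracting a multiple of $K_{m+2}$ from $Y_2$.

Adding these bounds proves the lemma. ∎

For odd weights we need conservation laws.

**Lemma 5.** Let $(Y_i)$ be a cocycle of relative weight $w\geq1$. For $b=0,1,2$ there is a functional $F_b$ of weight $2b+2+w$ with
$$D_{Y_i}\int h_b+D_iF_b=0\qquad(i=1,2).\tag{5}$$

*Proof.* Work over $\mathbb C[\theta]/(\theta^2)$, where the flows $P_i=K_i+\theta Y_i$ commute. Let $P_i'=\sum_j(\partial P_i/\partial u_j)\partial^j$. Filter pseudodifferential operators by order, giving $\theta$ the order $-w-1$. Then $(2i+1)!!\,P_i'$ is monic of order $2i+1$.

For large $N$, let $\Lambda=\partial+\cdots$ be the $(2N+1)$-st root of $(2N+1)!!\,P_N'$. Fix $i\le2$ and consider the derivation $T=D_{P_i}-[P_i',\cdot\,]$. Linearizing $[P_i,P_N]=0$ gives $T(P_N')=D_{P_N}(P_i')$, which has order at most 5.

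The order of $T(\Lambda^n)$ is $\operatorname{ord}T(\Lambda)+n-1$. So $T(\Lambda^{2b+1})$ has order at most $9-2N$, and has no residue when $N$ is large. The residue of a commutator is a total derivative. Hence $\int\operatorname{res}\Lambda^{2b+1}$ is conserved by $P_i$.

At $\theta=0$ this is a conserved functional of KdV of weight $2b+2$, hence a multiple of $\int h_b$. By (2), $(2N+1)!!\,\omega_N$ is the polynomial part of $(k^2+2u)^{N+1/2}$. So at $\theta=0$
$$\operatorname{res}\Lambda^{2b+1}\equiv\binom{b+1/2}{b+1}(2u)^{b+1}\bmod I,$$
and the multiple is nonzero. The coefficient of $\theta$ in the conservation law gives (5). ∎

**Lemma 6.** If $w\geq1$ is odd, then $\mathcal Z_w=\mathcal B_w$.

*Proof.* Functionals of odd weight have no terms of length 1 or 2, and this applies to the $F_b$. The linear term of $Y_i$ is a multiple of some $u_{2j}$, and $\int uu_{2j}\ne0$. So the quadratic part of (5) for $b=1$ shows that $Y_1$ and $Y_2$ have no linear terms.

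Let $r$ be the symbol of the shortest terms of $Y_1$, of length $n\ge2$. It has even degree. It suffices to show that $G_3\mid r$, since we can then subtract a coboundary, increase $n$, and repeat. For $n\ge4$ this is Lemma 3.

Let $n=2$. The quadratic part of (5) for $b=0$ gives $r(k,-k)=0$. Evaluate the cubic part for $b=1$ at $(k,-k,0)$, where $p_3=0$. This gives $r(k,-k)+2r(k,0)=0$. So $r(k,0)=0$, and $G_3\mid r$.

Let $n=3$ and $b\in\{1,2\}$. The cubic part of (5) shows that $F_b$ has no cubic term. Evaluate the quartic part at $(k,-k,l,-l)$, where again $p_3=0$:
$$l^{2b-2}\,r(k,-k,l)+k^{2b-2}\,r(l,-l,k)=0 .$$
These two equations force $r(k,-k,l)=0$, so $G_3\mid r$. ∎

### Uniqueness

The map $Y\mapsto\omega_Y$ induces a map
$$\mathcal Z_{2m}/\mathcal B_{2m}\longrightarrow S_m/\mathbb C u^{m+1}k.\tag{6}$$
Indeed, Miura transformations preserve $\omega$, and $Z=u^{m+1}$ changes it by a multiple of $u^{m+1}k$. The first variations of the family $X(V,s,\phi)$ are cocycles, so (4) shows that (6) is surjective. By Lemma 4 it is an isomorphism.

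Let $X$ be as in Theorem A. Let $X'$ be the member of our family whose dispersion relation is the part of $\omega_X$ that is odd in $k$. Suppose that $X-X'$ begins with a term $Y$ of relative weight $w$. By Lemma 2, $Y\in\mathcal Z_w$.

If $w$ is odd, then $Y\in\mathcal B_w$ by Lemma 6. If $w$ is even, then $\omega_Y=0$, and $Y\in\mathcal B_w$ by (6). In both cases $Y=[K_1,Z]$, and $Z\in I$ because $Y$ has no part of degree one. A Miura transformation of relative weight $w$ therefore removes $Y$.

The product of these transformations converges and takes $X$ to $X'$. This proves parts 1, 2 and 4. ∎

## 5. Proof of Theorem B

We use the Burgers model. First, $\dim\mathcal Z_w/\mathcal B_w\le2$ for $w\ge1$. To see this, remove the linear term of $Y_2$ by subtracting a multiple of $K_{w+2}$, and filter by length. Length 1 contributes at most one dimension. So does length 2, where we work modulo $G_2=-2k_1k_2$.

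If the shortest terms of $Y_1$ have length $n\ge3$, the proof of Lemma 3 gives $G_2\hat Y_2/2=G_3\hat Y_1/6$. Here $G_2$ and $G_3$ are coprime, so a coboundary removes these terms. This proves the bound.

Now take any flow $vu_1+\alpha u_2+\beta u_1^2+\cdots$ with lowest part $K_1$. Define $\rho=u+O(u^2)$ and $\kappa$ by
$$(\alpha\rho')'=\beta\rho',\qquad \kappa=\alpha\rho'/v'.$$
The first equation says that $\int\rho$ is conserved through degree 2. Thus $\rho$ and $\kappa$, regarded as functions of $v$, are invariant under $u\mapsto\phi(u)$. They are also Miura invariant, since Miura transformations do not change the terms of degree at most 2. When $v=u$, the pairs $(\rho,\kappa)$ and $(\alpha,\beta)$ determine each other.

The invariants of weight $w$ are the coefficient of $v^{w+1}$ in $\rho$ and that of $v^w$ in $\kappa$. We compute their first variations, using $\omega_a=u^{[a]}k+\frac12u^{[a-1]}k^2+O(k^3)$.

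For the parameter $s_{w+1}$ we have $v=u+s_{w+1}u^{[w+1]}$, $\alpha=v'/2$ and $\rho=u$. So $\kappa$ is unchanged, and the variation of $\rho(v)$ is $-v^{[w+1]}$.

For the parameter $V_{w-1,0}$, formula (3) gives $\delta\omega=\omega_{w-1}(u^2/2+uk)$. The conserved density $\tilde\Omega_{00}$ gives $\delta\rho=-u\,u^{[w]}$ at fixed $u$. Hence
$$\delta\log\kappa=2\,\delta\alpha+\delta\rho'-\delta v'=\Big(2w+\tfrac{w(w-1)}2-(w+1)-\tfrac{w(w+1)}2\Big)u^{[w]}=-u^{[w]}.$$

The two variations are independent. So we can choose $V$ and $s$ inductively to realize any $(\rho,\kappa)$, and then choose $\phi$ to make $v=u$. This proves existence.

It also shows that the linearized invariants give an isomorphism $\mathcal Z_w/\mathcal B_w\to\mathbb C^2$. Uniqueness follows from Lemma 2, exactly as in Section 4.

Finally, a conservation law has $\beta=\alpha'$. Conversely, if $\beta=\alpha'$ then $\rho=u$, and taking $\tilde\Omega_{00}$ as the new variable is a Miura transformation to a conservation law. ∎

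## 6. Proof of Theorem C

We return to KdV. Put $P_{ij}=\int h_ih_j$. For $m\ge0$, let $\mathcal P_m$ be the span of the $P_{ij}$ with $i+j=m+1$ and $i\ge j\ge-1$. These $\lceil m/2\rceil+2$ functionals have weight $2m+6$.

### Constructing commuting Hamiltonians

Let $\mathcal M$ be the set of sequences $\eta_a=h_a+(\text{higher even weight})$, $a\ge2$, whose integrals commute. Put $\eta_a=h_a$ for $a\le1$.

**Lemma 7.** Let $m\ge1$ and $\eta\in\mathcal M$, and let $Y\in\mathcal P_m+D_1\mathcal F$ have weight $2m+6$. Then some $\eta'\in\mathcal M$ agrees with $\eta$ in relative weights less than $2m$ and satisfies
$$\int\eta_2'=\int\eta_2+Y+(\text{higher weight}).$$

*Proof.* Canonical transformations realize $D_1\mathcal F$. Adding a multiple of $\eta_{m+2}$ to $\eta_2$ realizes $P_{m+2,-1}$. It remains to realize the other $P_{ij}$.

Let $\mathcal D_i$ be the flow of $\int\eta_{i+1}$. Define $J_{ai}$, without constant term, by $\partial J_{ai}=\mathcal D_i\eta_a$. Then $\mathcal D_jJ_{ai}=\mathcal D_iJ_{aj}$. For $a>b\ge-1$ with $a+b=m$, set
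$$\dot\eta_{i+1}=\eta_aJ_{bi}-\eta_bJ_{ai}\qquad(i\ge1).$$
This has relative weight at least $2m$, and
$$\mathcal D_j\dot\eta_{i+1}-\mathcal D_i\dot\eta_{j+1}=\partial\,(J_{aj}J_{bi}-J_{ai}J_{bj}).$$
So the integrals of $\eta+\theta\dot\eta$ commute modulo $\theta^2$. This holds with coefficients in any commutative $\mathbb C$-algebra.

Apply it to the algebra $R$ generated by the coefficients of the $\eta_a-h_a$, modulo the commutation relations. This algebra is graded by relative weight. We obtain a homomorphism $R\to R[\theta]/(\theta^2)$, that is, a derivation of $R$, and it lowers weight by $2m$.

The derivation is locally nilpotent, so its multiples exponentiate to automorphisms of $R$. These act on $\mathcal M=\operatorname{Hom}(R,\mathbb C)$. They fix the coordinates of weight less than $2m$, and translate those of weight $2m$ by multiples of the value of $\dot\eta$ at KdV.

At KdV, the identity $D_1h_a=D_ah_1$ and the recursion for $h_a$ give $J_{a1}=(2a+3)h_{a+1}-uh_a-\frac23\partial^2h_a$. Therefore
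$$\int\dot\eta_2=(2b+3)P_{a,b+1}-(2a+3)P_{a+1,b}.$$
Together with $P_{m+2,-1}$, these span $\mathcal P_m$. ∎

### The linear problem

Lemma 1(b) and the filtration by degree give $\mathcal F=\mathcal N\oplus D_1\mathcal F$. Here we use that every functional of degree zero extends to a conserved functional of KdV.

Let $\mathcal H_w$ be the space of $Y\in\mathcal N$ of weight $w+6$ with $D_2Y\in D_1\mathcal F$. Lemma 7, applied to $\eta=h$, shows that $\mathcal P_m$ projects into $\mathcal H_{2m}$ for $m\geq1$.

For a functional of weight $2m+6$, let $\Phi$ list the coefficients of
$$u^{m+3},\qquad u^mu_1^2,\qquad u^{m+3-2g}u_2^g\quad(2\le g\le (m+3)/2)$$
in its projection to $\mathcal N$. There are $\lceil m/2\rceil+2$ of them.

**Lemma 8.** For odd $w\geq1$, $\mathcal H_w=0$. For $m\ge1$, both the projection $\mathcal P_m\to\mathcal H_{2m}$ and the map $\Phi:\mathcal H_{2m}\to\mathbb C^{\lceil m/2\rceil+2}$ are isomorphisms.

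*Proof. Upper bound.* Suppose $D_2Y=D_1Y_2$. Subtracting a conserved functional if necessary, assume that $Y_2$ has no quadratic term. If the shortest terms of $Y$ have length $n\ge5$, then $p_3\hat Y_2/3=p_5\hat Y/15$, so $p_3\mid\hat Y$. Shortest terms divisible by $p_3$ can be removed modulo $D_1\mathcal F$.

So $\dim\mathcal H_w$ is at most the sum of the dimensions of $\mathbb C[p_2]$, $\mathbb C[p_2]$ and $\mathbb C[p_2,p_4]$ in degrees $w+2$, $w$ and $w-2$, coming from lengths 2, 3 and 4. This sum is $0$ for odd $w$ and $\lceil m/2\rceil+2$ for $w=2m$.

*Independence of the $P_{ij}$ modulo $D_1\mathcal F$.* We use induction on $m$. For $m=0$ the two functionals are $\int(u^3-u_1^2)/6$ and $\int(u^3/2-u_1^2/3)$. They are independent, and $\Phi$ is injective on their span.

The Galilean generator $\partial_u$ preserves $\mathcal N$ and commutes with $D_1$ on functionals. It satisfies $\partial_uP_{ij}=P_{i-1,j}+P_{i,j-1}$, with $h_{-2}=0$. Put $n=m+1$, and consider a combination $\sum_{i+j=n}\gamma_{ij}P_{ij}$ with $\gamma$ symmetric whose class is killed by $\partial_u$. By induction, $\gamma_{i+1,j}+\gamma_{i,j+1}=0$. So $\gamma=0$ if $n$ is odd, and if $n$ is even the combination is a multiple of
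$$\Theta_n=\sum_{i+j=n,\ i,j\ge-1}(-1)^iP_{ij}.$$

The series $y(z)=\sum z^i/(2i+1)!!$ satisfies $2zy'+y=1+zy$. So $\sigma(z)=y(z)y(-z)$ satisfies $2z\sigma'+2\sigma=y(z)+y(-z)$. For even $n$ this gives
$$\sum_{i+j=n,\ i,j\ge0}\frac{(-1)^i}{(2i+1)!!\,(2j+1)!!}=\frac1{(n+1)\,(2n+1)!!}.$$
Including the term $-2\int h_{n+1}$, the quadratic part of $\Theta_n$ is
$$\Big(\frac1{n+1}-1\Big)\frac{1}{(2n+1)!!}\int uu_{2n}\ne0 .$$
Elements of $D_1\mathcal F$ have no quadratic part. This proves independence, and with the upper bound it gives $\mathcal P_m\cong\mathcal H_{2m}$.

*Injectivity of $\Phi$.* We again use induction on $m$. The operator $\partial_u$ differentiates the coefficients in (1), so it kills any element of $\ker\Phi$. It therefore suffices to prove $\Phi(\Theta_{2g-2})\ne0$, where $m=2g-3$.

By [BR, Theorem 3.9], for any constants $A_1\ne0,A_2,A_3,\dots$ there is an integrable Hamiltonian in standard form with these coefficients and with all $a_\lambda$ constant. Take $A_1=-1/6$, $A_g=1$, and the remaining constants zero.

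Its first difference from $\int h_2$ is a nonzero element of some $\mathcal H_w$ with $w\le4g-6$, and it is killed by $\partial_u$. If $w<4g-6$, it lies in $\ker\Phi$, contrary to the induction hypothesis. So it is a multiple of the class of $\Theta_{2g-2}$, and its coefficient of $u_2^g$ is 1. ∎

### Conclusion

By Lemmas 7 and 8 we can adjust $\eta\in\mathcal M$ weight by weight so that $\int\eta_2$ is in standard form, with $A_0=u^3/6$ and with the prescribed $A_g(u)$. Linear combinations of the $\int\eta_a$ give the required $H_i$. This proves existence and evenness.

If two integrable standard forms have the same $A_g$, their first difference lies in some $\mathcal H_w$ by Lemma 2. It vanishes by Lemma 8.

Finally, suppose that a canonical transformation relates two such standard forms. Composing it with the flow of a conserved functional, we may assume that its generator has no part of degree zero. If the generator is nonzero, its term $F$ of lowest degree makes the first difference equal to $\pm D_{uu_1}F$. This is not in $\mathcal N$, by Lemma 1(b). So the two forms coincide. ∎

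## 7. Normal forms and general coefficient functions

The map $[uu_1,\cdot\,]$ is linear over functions of $u$ and preserves $\mathbb Q[u_1,u_2,\dots]$. In each degree at least 3, fix a complement to its image in that ring. Every deformation is Miura equivalent to a *normal* one, whose terms of degree at least 3 lie in these complements with function coefficients.

In Theorems A and B the normal form is unique. Indeed, a symmetry $X_f$ cancels the part of degree one of any Miura transformation, and Lemma 1(a) then applies.

For conservation laws one may instead use the normal form of [ALM1, ALM2], which is unique under transformations $u\mapsto u+\partial(\cdot)$. If $u\mapsto u+Z$ relates two conservation laws, then $\int Z$ is conserved, so $Z\in\partial\mathcal A$ by Lemma 1(b). Hence Theorem A gives all three assertions of the Arsie–Lorenzoni–Moro conjecture as stated in [BXY].

**Proposition 9.** In Theorems A–C, each coefficient of the normal or standard form is a universal polynomial in the free functions, their derivatives, and the inverse of the leading function ($c_2$, $\alpha$ or $A_1$). The classifications therefore hold for smooth or analytic coefficients wherever the leading function does not vanish, with $c_1\equiv0$ in Theorem A.

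*Proof.* Our constructions are defined over $\mathbb Q$ and work over any field of characteristic zero. After the initial scaling, each step is polynomial. So the value at $u=0$ of each coefficient is a universal polynomial in the Taylor coefficients of the free functions and the inverse of the leading value. The same holds for the symmetries $X_f$, with the Taylor coefficients of $f$ included, and for conserved functionals.

Apply this over the field $\mathbb C((v))$ to the Galilean transform $X(u+v)-vu_1$, which is again integrable and normal. For Hamiltonians, subtract multiples of $\int u^2$ and $\int u$ instead. The formulas then hold identically in $v$.

The commutation relations are now polynomial identities in jets. They hold for all formal data, hence for all smooth data. This gives existence. Uniqueness follows by Taylor expansion at each point. ∎

## 8. Proof of Theorem D

We apply to the Riemann hierarchy a canonical transformation with poles at $u_1=0$, and cancel the poles in the Hamiltonians order by order. The cancellation requires division by $u_2$. A grading guarantees that enough factors $u_2$ are always present.

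### The grading

Let $L=\mathbb C[u_1^{\pm1},u_2,u_3,\dots]$. Let $f_j$, for $j\ge1$, be symbols of degree zero standing for the derivatives $f^{(j)}(u)$ of an arbitrary function $f$. Thus $\partial f_j=f_{j+1}u_1$. Put $M=\bigoplus_{j\ge1}f_jL$, and grade by
$$\nu(u_n)=3-n,\qquad \nu(f_j)=3-3j .$$
The only generators with $\nu>0$ are $u_1$ and $u_2$. The operator $\partial$ lowers $\nu$ by 1 and $\delta/\delta u$ lowers it by 3, so the Poisson bracket lowers it by 7. We write $L^{\ge r}$ and $M^{\ge r}$ for the parts with $\nu\ge r$.

The derivation $\xi_f=D_{fu_1}-f\partial$ satisfies
$$\xi_f(u_n)=\sum_{i=1}^n\binom ni(\partial^if)\,u_{n+1-i}.$$
So it maps $L$ to $M$ and raises $\nu$ by 2. If $F''=f$, then
$$\Big\{\int\kappa,\int F(u)\Big\}=\int D_{fu_1}\kappa=\int(\xi_f\kappa-f_1u_1\kappa).\tag{7}$$
It follows that for $\kappa\in L^{\ge7}$, the operator $\{\int\kappa,\cdot\}$ sends both $\int F$ and $\int M^{\ge9}$ into $\int M^{\ge9}$.

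### Polar parts

Write $\equiv$ for equality modulo total derivatives and expressions without a pole in $u_1$.

**Lemma 10.** Every $h\in M^{\ge9}$ satisfies
$$h\equiv\sum_jf_j\,\pi_j\,\frac{u_2}{u_1},\qquad \pi_j\in\mathbb C[u_2,u_3,\dots],\quad \nu(\pi_j)\ge7+3j .$$

*Proof.* Consider a monomial $u_1^{-r}q$ of $h$, with $r\ge1$ and $q$ free of $u_1$. Then $\nu(q)>0$, so $u_2$ divides $q$. If $r\ge2$, then
$$u_1^{-r}q\equiv\frac{u_1^{1-r}}{r-1}\,\partial(q/u_2).$$
This preserves $\nu$ and the degree, and it lowers the order of the pole. Repeat until $r=1$. The bound on $\nu(\pi_j)$ follows from $\nu(f_ju_2/u_1)=2-3j$. ∎

Let $B=\mathbb C[u_2^{\pm1},u_3,\dots]$, and let
$$U(x)=u+\sum_{n\ge2}u_n\frac{x^n}{n!}$$
be the Taylor series of a function at a critical point. For $h\in L[u]$, define
$$\operatorname{Res}h=\operatorname{res}_{x=0}h(U,U',U'',\dots)\,dx\in B[u].$$
This map kills total derivatives and polynomials. For $r\in\mathbb C[u,u_2,u_3,\dots]$ it satisfies $\operatorname{Res}(r\,u_2/u_1)=r$.

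Take $f$ to be a polynomial. We have
$$\xi_fu=0,\qquad \xi_fu_1=f'u_1^2,\qquad \xi_fu_2=3f'u_1u_2+f''u_1^3 .$$
So setting $u_1=0$ turns $\xi_f$ into a derivation $\bar\xi_f$ of $B[u]$ that kills $u$ and $u_2$. Also $\xi_f(u_2/u_1)$ is a polynomial. Hence, for $r$ as above,
$$D_{fu_1}\Big(r\,\frac{u_2}{u_1}\Big)\equiv(\bar\xi_fr)\,\frac{u_2}{u_1}.\tag{8}$$

**Lemma 11.** The algebra $B$ is a polynomial ring over $\mathbb C[u_2^{\pm1}]$ in homogeneous generators $s_j$ and $\gamma_{2j+1}$, $j\ge1$, with
$$\deg s_j=-1,\quad \nu(s_j)=1-3j,\qquad \deg\gamma_{2j+1}=2j,\quad\nu(\gamma_{2j+1})=-2j .$$
In these coordinates
$$\bar\xi_f=\sum_{j\ge1}f^{(j)}(u)\,\frac{\partial}{\partial s_j}.$$

*Proof.* Define $x(y)=y+\sum_{j\ge2}\gamma_jy^j$ by $U(x(y))=u+u_2y^2/2$. Then $\gamma_j$ equals $-u_{j+1}/((j+1)!\,u_2)$ plus a polynomial in $u_3/u_2,\dots,u_j/u_2$. So the $\gamma_j$ freely generate $B$ over $\mathbb C[u_2^{\pm1}]$. They satisfy $\deg\gamma_j=j-1$ and $\nu(\gamma_j)=1-j$.

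By the definition of $\xi_f$, we have $\bar\xi_fU=(f(U)-f(u))\,U'$. Applying $\bar\xi_f$ to the equation that defines $x(y)$ gives
$$\bar\xi_f\,x(y)=f(u)-f(u+u_2y^2/2).$$
Now take $s_j=-j!\,(2/u_2)^j\gamma_{2j}$. ∎

### The construction

Start with $H_F=\int F(u)$. We shall apply transformations $\exp\{\int\kappa,\cdot\}$ with $\kappa\in L^{\ge7}$ of increasing degrees. At every stage the $H_F$ commute. By (7), each part $H_F^{[d]}$ of degree $d>0$ is given by a single element of $M^{\ge9}$, valid for all $F$.

Suppose that the parts of degree less than $d$ have polynomial densities. By Lemma 10, the density of $H_F^{[d]}$ is congruent to $\sum_j f_j\pi_j\,u_2/u_1$.

Let $F,\tilde F$ be polynomials with second derivatives $f,\tilde f$. The part of degree $d+1$ of $\{H_F,H_{\tilde F}\}=0$ shows that
$$D_{\tilde fu_1}H_F^{[d]}-D_{fu_1}H_{\tilde F}^{[d]}$$
has a polynomial density. Take residues and use (8) and Lemma 11:
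$$\sum_{i,j}f^{(i)}(u)\,\tilde f^{(j)}(u)\Big(\frac{\partial\pi_i}{\partial s_j}-\frac{\partial\pi_j}{\partial s_i}\Big)=0 .$$
Since $f$ and $\tilde f$ are arbitrary, the form $\sum\pi_j\,ds_j$ is closed. So $\pi_j=\partial\rho/\partial s_j$, where
$$\rho=\int_0^1\sum_js_j\,\pi_j(ts)\,dt\in B$$
and the coordinates other than the $s_j$ are held fixed.

This element has degree $d-2$, and all its terms have $\nu\ge(1-3j)+(7+3j)=8$. Since $u_3,u_4,\dots$ have $\nu\le0$, every monomial of $\rho$ contains $u_2$ to a power at least 8. **Thus $\rho$ is a polynomial**, and $\rho\,u_2/u_1\in L^{\ge7}$.

Choose any $\rho_0\in\mathbb C[u_2,\gamma_3,\gamma_5,\dots]$ of degree $d-2$ with $\nu\ge8$. It is a polynomial in $u_2,u_3,\dots$ for the same reason, and $\bar\xi_f\rho_0=0$. Apply the transformation with
$$\kappa=(\rho_0-\rho)\,\frac{u_2}{u_1}.$$
It leaves degrees less than $d$ unchanged, and it adds $\int D_{fu_1}\kappa$ in degree $d$. By (8), the new $H_F^{[d]}$ has a polynomial density. This completes the induction.

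In the limit we obtain Hamiltonians $H_F$ with polynomial densities in every degree. Their brackets are total derivatives of expressions that may have poles in $u_1$. But $\partial$ strictly increases the order of such a pole, so these expressions have none. Hence the $H_F$ commute in $\mathcal F$.

Put $H=H_{u^3/6}$. Here $f_1=1$ and $f_j=0$ for $j\geq2$, so all corrections are independent of $u$. Thus $\partial_uH=\int u^2/2$, and the hierarchy is tau-symmetric by [BR, Remark 3.3]. Every correction has $\nu\ge9$, hence at least five factors $u_n$ with $n\geq1$. So $\omega_X=uk$.

### The parameters

Consider a monomial $\rho_0=u_2^N\prod_i\gamma_{2j_i+1}$ of degree $2g-2$, and put $J=\sum j_i$. Then $\nu(\rho_0)=g-1-3J$. The condition $\nu\ge8$ becomes $J\le(g-9)/3$, which gives the stated number of parameters.

For $g\geq9$, take $\rho_0=0$ at all orders less than $2g$, and $\rho_0=u_2^{g-1}/(3g-2)$ at order $2g$. By (7),
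$$\Big\{\int\frac{u_2^g}{u_1},\int\frac{u^3}6\Big\}=(3g-2)\int u_2^g .$$
So $H=\int(u^3/6+u_2^g+\cdots)$, as required.

### Inequivalence

Suppose two choices of parameters first differ in degree $d$, by $\rho_0\neq0$. Put $\Gamma=\int\rho_0u_2/u_1$ and $W=\partial\,\delta\Gamma/\delta u$. The two flows agree through degree $d$, and in degree $d+1$ they differ by $\pm[uu_1,W]$.

Suppose they are Miura equivalent. Cancel the part of degree one of the transformation by the flow of a suitable $H_F$. By Lemma 1(a), the transformation then has no correction of degree less than $d$, and its term of degree $d$ is $\pm W$. So $W$ has no pole, and neither does $\delta\Gamma/\delta u$.

Let $E=\sum_n u_n\,\partial/\partial u_n$. Integration by parts gives
$$0=\operatorname{Res}\Big(u\,\frac{\delta\Gamma}{\delta u}\Big)=\operatorname{Res}\Big(E(\rho_0)\,\frac{u_2}{u_1}\Big)=E(\rho_0).$$
This is impossible, because $\rho_0$ is a nonconstant polynomial.

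The choice in which all parameters vanish is the Riemann hierarchy, so every other choice is nontrivial. None is equivalent to a Hodge hierarchy, because the Miura invariant $c_2$ vanishes here and is nonzero for every Hodge hierarchy. ∎
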